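# Cyclic covers lift in towers, and every $p$-group is a weak local Oort group

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove Saïdi's refined Oort conjecture: every lift to characteristic zero of a subcover of a cyclic cover of curves extends to a lift of the whole cover. We also determine the finite groups that have at least one liftable action on $k[[z]]$. Every finite $p$-group is among them. Both proofs first deform the cover in characteristic $p$.

## 1. Introduction

Let $k$ be an algebraically closed field of characteristic $p>0$, with $p=2$ allowed. Curves are smooth, projective and geometrically connected. A *lifting ring* is a complete discrete valuation ring of characteristic zero with residue field $k$. The Oort conjecture, proved by Obus–Wewers [OW] and Pop [Po], says that every cyclic cover of $k$-curves lifts over some lifting ring.

### Lifting in towers

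Saïdi [Sa, Conj-O-Rev] conjectured that the lift of a subcover can be prescribed arbitrarily. He proved a version in which the special fibre may be singular. Dang proved the conjecture for covers of order four [Da2], proved its equal-characteristic analogue [Da1], and studied the associated Hurwitz tree obstruction [Da3]. The method of [OW] extends those lifts whose branch points lie in a sufficiently small disc. We prove the conjecture in general.

**Theorem A.** *Let $Y\to X$ be a Galois cover of $k$-curves with cyclic group $G$, and let $H\subset G$ be a subgroup. Let $\mathcal Z\to\mathcal X$ be any lift of $Y/H\to X$ over a lifting ring $R$. After a finite extension of $R$, there is a lift $\mathcal Y\to\mathcal X$ of $Y\to X$ with $\mathcal Y/H=\mathcal Z$. The same holds for cyclic extensions of $k[[t]]$.*

When this conclusion holds, we say that the given lift *extends*.

### Weak local Oort groups

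A finite group is a *weak local Oort group* if some faithful action of it on $k[[z]]$ lifts to $R[[z]]$ for a lifting ring $R$. Besides cyclic groups, the known examples include:

- elementary abelian $p$-groups (Matignon [Ma]);
- for $p=2$, the dihedral group of order $8$ (Brewis [Br]) and $A_4$ (Bouw; Obus [Ob2]);
- the groups $\mathbb Z/p^n\rtimes\mathbb Z/m$ with faithful action (Obus [Ob1]).

The recent preprint [Di] concerns dihedral groups of order $2p^n$.

Whether every $p$-group is a weak local Oort group is a question going back to [Ma]; see [Ob3, Question 8.3]. Chinburg, Guralnick and Harbater showed that weak local Oort groups belong to their class of Green–Matignon groups, and asked whether the converse holds [CGH, Theorem 1.8 and Question 1.9].

For a character $\theta:C\to k^\times$, let $\mathbb F_p(\theta)$ be the subfield of $k$ generated by its values. It is an irreducible $\mathbb F_p[C]$-module through $\theta$.

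**Theorem B.** *For a finite group $G$, the following are equivalent.*

*(a) $G$ is a weak local Oort group.*

*(b) $G$ acts faithfully by $R$-algebra automorphisms on $R[[z]]$, for some lifting ring $R$.*

*(c) $G=P\rtimes C$ with $P$ a $p$-group and $C$ cyclic of order prime to $p$. If $C\ne1$, then the centralizer $C_P(C)$ is cyclic, and there is a faithful character $\theta$ of $C$ such that every chief factor of $G$ inside $P$ is, as a $C$-module, trivial or isomorphic to $\mathbb F_p(\theta)$.*

In particular, **every finite $p$-group is a weak local Oort group.**

The question of [CGH] has a negative answer for every $p$. Take a prime $m\neq3$ dividing $p^2+p+1$, so that $p$ has order $3$ modulo $m$, and a faithful character $\theta$ of $\mathbb Z/m$. Consider
$$(\mathbb F_p(\theta)\oplus\mathbb F_p(\theta^{-1}))\rtimes\mathbb Z/m .$$
It satisfies [CGH, Definition 1.7], because $\mathbb Z/m$ acts without nonzero fixed points and $m\nmid p-1$. It violates (c), because $-1$ is not a power of $p$ modulo $m$.

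### Method

We use the strategy of Obus [Ob1], which builds on [Po] and [OW]. One deforms a cover in characteristic $p$, equivariantly for the tame part of the group, until its ramification is simple. One then lifts the deformed cover and specializes back.

For Theorem A, we choose the deformation inside the branch of the moduli space that contains the prescribed lift. For Theorem B, we construct a deformation in which all noncyclic inertia disappears. The two proofs are independent. Only the first uses [Da1].

## 2. Standard tools

**(T1) Local–global principle** [BM, Théorème 3.3.4]. Let a finite group act faithfully on a $k$-curve. Let $R$ be a complete discrete valuation ring with residue field $k$, of either characteristic. Any choice of lifts to $R$ of the local actions, one for each ramified orbit, is induced by a lift of the curve with its action.

**(T2) Patching in towers** ([Sa]; see also [Da1]). In Theorem A, the given lift extends if the induced local lifts extend at every point of $Y$.

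**(T3) Harbater–Katz–Gabber covers** [Ka]. Every $G$-Galois extension $k[[z]]/k[[t]]$ is the completion at $0$ of a $G$-cover of $\mathbb P^1$ that is totally ramified at $0$, tame at $\infty$, and étale elsewhere.

**(T4) The Oort conjecture** [OW], [Po]. Over any algebraically closed field of characteristic $p$, a faithful action on a curve with cyclic stabilizers lifts to characteristic zero.

**Lemma 1.** *Let $\mathcal M$ be a Deligne–Mumford stack of finite type over $W(k)$, and let $\kappa\supset k$ be algebraically closed. A point of $\mathcal M(\kappa)$ lifts to a complete discrete valuation ring of characteristic zero with residue field $\kappa$ if and only if it lies in the closure of the characteristic-zero locus.*

*Proof.* Necessity is clear. For sufficiency, pass to an étale chart and make the flat base change to $W(\kappa)$. In the complete local ring of the point, $p$ is not nilpotent. Divide by a prime ideal maximal among those not containing $p$. The quotient is a one-dimensional domain, finite over $W(\kappa)$. Its normalization is the required ring. ∎

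## 3. Proof of Theorem A

### 3.1. Results used

Consider a $\mathbb Z/p^n$-cover in characteristic $p$ at a point with local parameter $t$. It is given locally by a Witt vector $(f_1,\dots,f_n)$ in *standard form*: each $f_i$ is a polynomial in $t^{-1}$ with no exponent divisible by $p$. The largest upper ramification break of the $\mathbb Z/p^i$-quotient is
$$u_i=\max_{j\le i}p^{i-j}\deg f_j$$
[OW, §2]. We put $u_i=0$ if this quotient is unramified, and $u_0=0$. Thus $u_i\ge pu_{i-1}$. Following Pop, we say there is *no essential ramification* if $u_i<pu_{i-1}+p$ for all $i\geq1$.

A *one-point lift* is a lift, with base $\mathbb P^1_R$, of a $\mathbb Z/p^n$-cover of $\mathbb P^1_k$ branched only at $0$. Let $\Sigma_i$ be the geometric branch locus of the generic fibre of its $\mathbb Z/p^i$-quotient. It consists of $u_i+1$ points of the open unit disc. After enlarging $R$ and translating, we assume $0\in\Sigma_1$. Normalize $v(p)=1$ and put
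$$r_i=\frac1{(p-1)u_i}.$$

The $i$-th quotient has a continuous, piecewise linear depth function $\delta_i$ on $[0,\infty)$. It also has differential Swan conductors $\omega_i(r)$ for rational $r>0$. Put $\delta_0=0$.

**(F1)** [OW, Corollaries 5.11, 5.13, 5.15]. We have $\delta_i(0)=0$, and the right slope of $\delta_i$ at $r$ is $\#\{b\in\Sigma_i:v(b)>r\}-1$. Moreover,
$$\omega_i(r)=\frac{c\,dt}{\prod_{b\in\Sigma_i,\ v(b)\ge r}(t-\bar b)},$$
where $c\in k^\times$ and $\bar b$ is the reduction of $p^{-r}b$.

**(F2)** [We, Theorem 4.3]. If $\delta_{i-1}(r)\le 1/(p-1)$, then $\delta_i(r)\ge p\delta_{i-1}(r)$. If $p\delta_{i-1}(r)<\delta_i(r)<p/(p-1)$, then $\omega_i(r)$ is exact.

**(F3)** [OW, Theorem 3.4(i) and its proof in §6]. Suppose $\Sigma_i\subset\{v>r_i\}$ for all $i\le n$. Then the lift extends to every $\mathbb Z/p^{n+1}$-cover branched only at $0$ that has the given quotient. (The proof there constructs a character whose $p$-th power is the given one.)

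**(F4)** [Da1, Theorem 1.2]. The global statement of Theorem A holds with $k[[\pi]]$ in place of the lifting ring $R$.

### 3.2. Subcovers without essential ramification

In [OW] and [Ob1], lifts satisfying the hypothesis of (F3) are constructed. We show that, without essential ramification, every lift satisfies it.

**Lemma 2.** *For every one-point lift of a cover without essential ramification, $\Sigma_i\subset\{v>r_i\}$ for all $i$.*

*Proof.* Use induction on $i$, and suppose that $\rho=\min_{b\in\Sigma_i}v(b)\le r_i$. Put $u=u_{i-1}$, and let $\ell$ be the right slope of $\delta_i$ at $\rho$. By (F1), $\delta_i(\rho)=u_i\rho$ and $0\le\ell<u_i$.

We claim that $\ell\ge pu$. This is clear for $i=1$. For $i>1$, induction gives $\delta_{i-1}(r)=ur$ on $[0,r_{i-1}]$. If $\ell\le pu-1$, then (F2) and the concavity of $\delta_i$ give
$$pu\,r_{i-1}\le\delta_i(r_{i-1})\le u_i\rho+(pu-1)(r_{i-1}-\rho).$$
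Hence $r_{i-1}\le(u_i-pu+1)r_i$, that is, $u_i\le(u_i-pu+1)u$. If $u_i=pu$, this says $pu\le u$. If $pu<u_i<pu+p$, it implies $u_i\le pu$. Both are impossible, which proves the claim.

It follows that $e=u_i-pu$ lies in $[1,p-1]$, and that
$$p\delta_{i-1}(\rho)<\delta_i(\rho)\le 1/(p-1).$$
By (F2), $\omega_i(\rho)$ is exact, and so is $t^{pu}\omega_i(\rho)$. By (F1), the latter form is $dt/g$ for a polynomial $g$ of degree $e+1\le p$. This polynomial vanishes at $0$ and at some nonzero point.

Integrating the partial fraction expansion gives $dt/g=dF$ with $F(\infty)=0$. Since $g$ has at least two distinct roots, the rational function $F$ has degree at most $e-1$. So $F$ vanishes at $\infty$ to an order $j$ with $1\le j\le e-1<p$. Then $dF$ has order $j-1$ at $\infty$. But $dt/g$ has order $e-1$ there, a contradiction. ∎

**Corollary 3.** *Theorem A holds if $G=\mathbb Z/p^n$, $|H|=p$, and $Y/H\to X$ has no essential ramification at any point.*

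*Proof.* By (T2), the question is local. Where $Y/H\to X$ is unramified, use (T4). Elsewhere, (T3) and (T1) turn the local lift into a one-point lift, and Lemma 2 and (F3) apply. ∎

### 3.3. Reductions

By (T2), it suffices to prove the local statement. The prime-to-$p$ part is handled as in [GM].

Let $G=\mathbb Z/p^n\times\mathbb Z/m$ with $p\nmid m$, and suppose the theorem is known for $p$-groups. Extend the $p$-part of the given lift to a $\mathbb Z/p^n$-extension $R[[U]]/R[[T]]$. The tame part of the given lift is obtained by extracting a root of some $T-a$.

We may assume that $a$ is totally ramified in $R[[U]]$. Indeed, if both parts of the given lift are nontrivial, the $p$-part of its group fixes the unique fixed point of the tame part. Total ramification in a nontrivial quotient of $\mathbb Z/p^n$ implies total ramification. If one part is trivial, we are free to move $a$ or to translate the $p$-extension. We can therefore write $T-a=(\text{unit})\cdot U^{p^n}$, and $R[[U^{1/m}]]$ is the required lift.

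By induction on $|H|$, and by (T1), (T3) and (T4), we may now assume
$$G=\mathbb Z/p^n,\qquad n\ge2,\qquad |H|=p,\qquad \mathcal X=\mathbb P^1_R.$$

### 3.4. Counting parameters

For $i=n-1,n$, let $\mathcal H_i$ be the stack over $W(k)$ of smooth $\mathbb Z/p^i$-covers of $\mathbb P^1$ whose quotient curves have the same genera as the corresponding quotients of $Y$. These are Deligne–Mumford stacks of finite type. Quotients of smooth relative curves by fibrewise faithful actions commute with base change, so there is a morphism $q:\mathcal H_n\to\mathcal H_{n-1}$.

Let $N_i$ be the total conductor of the $\mathbb Z/p^i$-quotient. In characteristic zero it is the number of branch points. In characteristic $p$ it is $\sum(u_i+1)$, summed over the branch points of that quotient. The formula
$$2g_i-2=-2p^i+\sum_{j\le i}(p^j-p^{j-1})N_j$$
for the genera $g_i$ shows that the $N_i$ are constant on these stacks. Put $N=N_n-N_{n-1}$.

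In characteristic zero, $\mathcal H_i$ is étale over the configuration space of $N_i$ points. There $\mathcal H_i$ is smooth of dimension $N_i$, and $q$ is smooth of relative dimension $N$.

**Lemma 4.** *Let $\kappa\supset k$ be algebraically closed.*

*(i) A cover in $\mathcal H_{n-1}(\kappa)$ with essential ramification is defined over a field of transcendence degree less than $N_{n-1}$ over $k$.*

*(ii) The fibres of $q$ over $k$-points have dimension at most $N$.*

*Proof.* A cover of $\mathbb P^1$ is determined by its branch points and the standard-form Witt vectors at those points. The $j$-th component at a point has at most $u_j-\lfloor u_j/p\rfloor$ coefficients. Now
$$u_j-\lfloor u_j/p\rfloor\le u_j-u_{j-1},$$
with equality exactly when $u_j<pu_{j-1}+p$.

For (i), a branch point contributes at most $1+u_{n-1}$ parameters, including its position. It contributes fewer if it has essential ramification.

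For (ii), only the last components and the new branch points vary. An old branch point contributes at most $u_n-u_{n-1}$ parameters, and a new one at most $1+u_n$. These numbers add up to $N$. So every geometric point of the fibre is defined over a field of transcendence degree at most $N$. ∎

### 3.5. Completion of the proof

The given lift is an $R$-point of $\mathcal H_{n-1}$. Lift it to an étale chart of finite type, choose an irreducible component containing it, and let $S$ be the normalization of that component. After enlarging $R$, the lift is an $R$-point of $S$. Let $s\in S(k)$ be its specialization.

The scheme $S$ is normal and flat over $W(k)$, and $S_k$ has pure dimension $N_{n-1}$. The cover $Y$ defines a $k$-point $z$ above $s$ of
$$\mathcal H'=\mathcal H_n\times_{\mathcal H_{n-1}}S.$$

**Step 1: $z$ lies in the closure of the characteristic-zero locus of $\mathcal H'$.**

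The map $S\to\mathcal H_{n-1}$ is quasi-finite. By Lemma 4(i), the covers at the generic points of $S_k$ have no essential ramification. Ramification breaks are constructible in families, so the same holds on a dense open subset of $S_k$.

Choose a map $\operatorname{Spec}k[[\pi]]\to S_k$ sending the closed point to $s$ and the generic point into this open subset. By (F4), after a finite extension it lifts to $\mathcal H'$, with closed point $z$. Let $z'\in\mathcal H'(\kappa)$ be the geometric generic point of this lift.

By Lemma 1, the image of $z'$ in $S$ lifts to characteristic zero *inside $S$*. By Corollary 3, applied over $\kappa$, this lift extends. Hence $z'$ lies in the closure of the characteristic-zero locus of $\mathcal H'$, and so does its specialization $z$.

**Step 2: the given lift extends.**

By Step 1, an étale chart of $\mathcal H'$ has an irreducible component through $z$ that is flat over $W(k)$. Its generic fibre has dimension $N_{n-1}+N$. So its complete local ring $A$ at $z$ has dimension $N_{n-1}+N+1$.

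The ring $A_0=\widehat{\mathcal O}_{S,s}$ has dimension $N_{n-1}+1$. It is a domain because $S$ is normal and excellent.

By Lemma 4(ii), there are $h_1,\dots,h_N\in\mathfrak m_A$ such that $A/(\mathfrak m_{A_0},h_1,\dots,h_N)$ is Artinian. Then $A_1=A/(h_1,\dots,h_N)$ is finite over $A_0$, and $\dim A_1\ge\dim A_0$. Since $A_0$ is a domain, $A_0\to A_1$ is injective.

Thus $\operatorname{Spec}A_1\to\operatorname{Spec}A_0$ is finite and surjective. The given map $A_0\to R$ therefore extends to $A_1$ after a finite extension of $R$. This is a lift of $Y$ with the prescribed quotient, and Theorem A is proved. ∎

## 4. Theorem B: necessity

Clearly (a) implies (b). Assume (b), and view $G$ as a group of power series $f(z)$ under composition. Let $\mathfrak m$ be the maximal ideal of $R$. Put $\theta(f)=f'(0)\bmod\mathfrak m$, and let $\tilde\theta$ be the Teichmüller lift of this character.

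A subgroup $H$ of order prime to $p$ acts by multiplication by $\tilde\theta$ in the coordinate
$$|H|^{-1}\sum_{f\in H}\tilde\theta(f)^{-1}f(z).$$
Hence $P=\ker\theta$ is a $p$-group, and $G=P\rtimes C$ with $\theta$ faithful on $C$. Suppose $C\ne1$, and choose a coordinate in which $C$ acts linearly.

The stabilizer of $0$ is cyclic, since in characteristic zero it embeds in $R^\times$ by $f\mapsto f'(0)$. It contains $C$, whose only fixed point is $0$. Therefore $C_P(C)$ is the stabilizer of $0$ in $P$, and it is cyclic.

For $j\ge1$ put $P^{(j)}=\{f\in P:f(0)\in\mathfrak m^j\}$. For $f\in P$ and $a\in\mathfrak m^j$ we have $f(a)\equiv f(0)+a\pmod{\mathfrak m^{j+1}}$. So $P^{(j)}$ is a subgroup, and $f\mapsto f(0)$ gives a $C$-equivariant embedding
$$P^{(j)}/P^{(j+1)}\hookrightarrow\mathfrak m^j/\mathfrak m^{j+1},$$
where $C$ acts on the right through $\theta$. Each quotient is therefore a sum of copies of $\mathbb F_p(\theta)$. Since $P^{(1)}=P$ and $P^{(j)}=C_P(C)$ for large $j$, the Jordan–Hölder theorem for groups with operators gives (c).

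## 5. A deformation with cyclic inertia

**Theorem C.** *If $G$ satisfies (c), then $G$ acts on $O[[y]]$ over $O=k[[\pi]]$ so that the action is faithful modulo $\pi$ and every point has cyclic stabilizer.*

Here a *point* is a point of the open unit disc over an algebraic closure of $k((\pi))$.

For an elementary abelian group $V$, the idea is to use the equation $\prod_{v\in V}(y-\iota(v))=x$, where $\iota:V\to x^2O[[x]]$ is additive. The stabilizer of a point is the kernel of $\iota$ at that point, and for general $\iota$ it has order at most $p$. For arbitrary $G$ we add one chief factor at a time, keeping the values of $\iota$ on the later factors as free parameters.

### 5.1. Notation

Let $m=|C|$ and extend $\theta$ to $G$, with $\theta=1$ if $C=1$. Choose normal subgroups $P=P_0\supset\dots\supset P_n=1$ of $G$ whose quotients $Z_i=P_{i-1}/P_i$ are chief factors. Each $Z_i$ is an irreducible $\mathbb F_p[C]$-module on which $P$ acts trivially. Put
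$$G_i=G/P_i,\qquad V_i=Z_{i+1}\oplus\dots\oplus Z_n.$$

For a $k$-algebra $E$ with $G$-action and a power $q$ of $p$, let $E(q)$ denote $E$ with the twisted action
$$\sigma*f=\theta(\sigma)^q\sigma(f).$$
We write $\partial$ for the coboundary, so $(\partial f)_\sigma=\sigma*f-f$.

If $\iota:V\to E(1)$ is additive and equivariant, put
$$\Pi_V(Y)=\prod_{v\in V}(Y-\iota(v)).$$
This is an additive polynomial, and it defines an equivariant map $E(1)\to E(|V|)$. If $\iota$ is defined on $Z\oplus V$, then
$$\Pi_{Z\oplus V}=Q\circ\Pi_V=Q'\circ\Pi_Z,\tag{1}$$
where $Q(Y)=\prod_{c\in Z}(Y-\Pi_V(\iota c))$ and $Q'(Y)=\prod_{v\in V}(Y-\Pi_Z(\iota v))$. These are also additive and equivariant for the corresponding twists.

Let $G$ act on a variable $x$ by $\sigma x=\theta(\sigma)^{-|P|}x$, and put $s=x^m$. For each $i$, choose a $k$-basis of $\operatorname{Hom}(Z_i,k)$ consisting of $C$-eigenvectors. Multiply each by the unique $x^a$, with $0\le a<m$, that makes it an equivariant map $Z_i\to k[x](1)$. Call the resulting maps $\lambda_j$, extended by zero on the other summands.

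For any $k[s]$-algebra $B$ with trivial action, the $\lambda_j$ belonging to $Z_i$ form a $B$-basis of the equivariant maps $Z_i\to(B\otimes_{k[s]}k[x])(1)$. Let $J_i$ index the $\lambda_j$ belonging to $V_i$.

### 5.2. Two lemmas

Fix $i<n$, and write
$$\Gamma=G_{i+1},\qquad\bar\Gamma=G_i,\qquad Z=Z_{i+1},\qquad J=J_i\setminus J_{i+1}.$$

**Lemma 5.** *Let $\Omega$ be a finite $\bar\Gamma$-set with cyclic stabilizers. There is a cocycle $\gamma:\Gamma\to k^\Omega(1)$ such that, for each $\xi\in\Omega$:*

*(i) $\gamma_\sigma(\xi)\in\{\gamma_c(\xi):c\in Z\}$ for all $\sigma\in\Gamma$;*

*(ii) if a subgroup $I'\subset\Gamma$ fixes $\xi$, and $\gamma_c(\xi)=0$ for all $c\in I'\cap Z$, then $I'$ is cyclic.*

*Proof.* We may assume $\Omega$ is the orbit of $\xi$. Let $H\supset Z$ be the stabilizer of $\xi$ in $\Gamma$. We choose a cyclic subgroup $I$ with $H=ZI$, and an $H$-equivariant additive map $\ell:Z\to k(1)$ with kernel $L=I\cap Z$. In each case we check that every $I'\subset H$ with $I'\cap Z\subset L$ is cyclic.

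*Case 1: $H$ is a $p$-group.* Then $Z$ is central in $H$. Let $I$ be generated by a lift of a generator of $H/Z$, so that $|L|\le p$. Take any $\ell$ with kernel $L$.

The group $I'$ is clearly cyclic unless $I'\cap Z=L\neq0$ and its image in $H/Z$ has order $d>1$. In that case, lift a generator of the image to $cg\in I'$, with $c\in Z$ and $g\in I$. Since $g\ne1$, the group $\langle g\rangle$ contains $L$. So $(cg)^d=g^d$ generates $L$, and $cg$ generates $I'$.

*Case 2: $H$ is not a $p$-group and $Z\cong\mathbb F_p(\theta)$.* Choose $I$ as before. Its generator has no nonzero fixed point on $Z$, so $L=0$. Let $\ell$ be the inclusion of $\mathbb F_p(\theta)$ in $k$. Here $I'$ embeds in $H/Z$.

*Case 3: $H$ is not a $p$-group and $Z$ is a trivial module.* After moving $\xi$ in its orbit, write $H=H_p\rtimes C'$ with $1\ne C'\subset C$. The group $C'$ centralizes $Z$ and $H_p/Z$, so it centralizes $H_p$ by coprime action.

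By (c), $C'$ and $C$ have the same fixed points on every chief factor inside $P$. Hence $C_P(C')=C_P(C)$. Again by coprime action, $H_p$ lies in the image of this cyclic group. So $H$ is cyclic, and we take $I=H$ and $\ell=0$.

In all cases, $cg\mapsto\ell(c)$ is a well-defined cocycle $H\to\ell(Z)$. Shapiro's lemma gives a cocycle $\gamma$ with values in $\operatorname{Ind}_H^\Gamma\ell(Z)\subset k^\Omega(1)$ that induces its class. Coboundaries vanish on $Z$, so $\gamma_c(\xi)=\ell(c)$ for $c\in Z$. This proves (i) and (ii) at $\xi$. They follow at the other points because $\gamma|_Z$ is equivariant. ∎

**Lemma 6.** *Let $\Delta\in xO[[x]]$ be nonzero modulo $\pi$, and let $\psi:Z\to O[[x]]$ be additive. There are $w_j\in O$ such that*
$$\psi+\Delta\sum_{j\in J}w_j\lambda_j$$
*is injective modulo $\pi$ and has kernel of order at most $p$ at every point where $\Delta\ne0$.*

*Proof.* A general choice of $w_j\in k$ gives injectivity modulo $\pi$. So assume that $\psi$ already has this property, and regard $w_1,\dots,w_r$ as variables.

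For independent $c,c'\in Z$, vanishing at $c$ and $c'$ imposes two affine-linear conditions on $w$. They are independent wherever $\Delta\neq0$. Let $W\subset\operatorname{Spec}O[[x,w]]$ be the closure of the locus where $\Delta\ne0$ and some such pair of conditions holds. Since $O[[x,w]]$ is flat over $O[[x]][w]$, the set $W$ has codimension at least two. It does not contain the prime $(\pi,w_1,\dots,w_r)$.

A codimension-two component of $W$ lies in at most one hypersurface $w_r=a$ with $a\in\pi O$. Otherwise it would equal $\{\pi=w_r=0\}$, which contains that prime. So for some $a\in\pi O$, setting $w_r=a$ preserves both properties of $W$.

Repeat for the other variables. At the end, $W$ contains at most the closed point of $\operatorname{Spec}O[[x]]$. ∎

### 5.3. The induction hypothesis

A *system of level $i$* consists of the following data. First, we have rings
$$T=O[[t_j,t'_j:j\in J_i]],\qquad B=T[[s]]\subset\Lambda=T[[x]],$$
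and a map
$$\iota=\sum_{j\in J_i}(\alpha t_j+s^et'_j)\lambda_j:V_i\to\Lambda(1),\qquad 0\ne\alpha\in O,\quad e\ge0.$$
Second, we have a $\Lambda$-algebra $E=T[[y]]$, free of rank $|P/P_i|$, with a $G_i$-action extending the action on $\Lambda$. We require:

- **(S1)** $G_i$ acts faithfully on $E/\mathfrak m_TE=k[[y]]$.
- **(S2)** There is a cocycle $b:G_i\to E(1)$ with $\Pi_{V_i}(b)=\partial y$ in $E(|V_i|)$.
- **(S3)** All points of the *central fibre* $E_0=E/(t_j,t'_j)=O[[y]]$ have cyclic stabilizer.

At level $0$, take $E=\Lambda$, $y=x$, $b=0$, $\alpha=1$ and $e=0$. A system of level $n$ has $T=O$ and proves Theorem C. We may replace $O$ by a finite extension at any time.

We record two facts about a system of level $i$. Write $\bar P=P/P_i$. By (S1) and normality, $E^{\bar P}=\Lambda$ and $E^{\bar\Gamma}=B$.

**The discriminant.** Put
$$d=\prod_{1\ne\sigma\in\bar P}(y-\sigma y),\qquad D=s^2\prod_{\tau\in\bar\Gamma}\tau(d)\in B.$$
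Condition (S1) is equivalent to $D\notin\mathfrak m_TB$. Points where $D\neq0$ have trivial stabilizer.

By Euler's formula, $D$ is the $\bar P$-trace of $Dy^{|\bar P|-1}/d\in E$. Multiplication by a trace kills the higher cohomology of $\bar P$, and $[\bar\Gamma:\bar P]$ is prime to $p$. Therefore
$$D\cdot H^r(\bar\Gamma,E(q))=0\qquad(r>0).\tag{2}$$

**Base change.** Let $T'$ be a power series ring over $O$. Let $\varphi:B\to B'=T'[[s]]$ be a continuous $O[[s]]$-algebra map sending all $t_j,t'_j$ into $(\mathfrak m_{T'},s^2)$. Then
$$E\otimes_BB'=T'[[y]].\tag{3}$$
Indeed, the left side is local and finite free over $B'$, with maximal ideal $(\mathfrak m_{T'},s,y)$. Since $s\in(\mathfrak m_T,y)E$, we have $s\in(\mathfrak m_{T'},s^2,y)$ after base change. So the maximal ideal is $(\mathfrak m_{T'},y)$, and (3) follows by comparing dimensions. The element $\varphi(D)$ is still a trace, so (2) persists.

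### 5.4. The induction step

Start with a system of level $i<n$, and put $V=V_{i+1}$, so that $V_i=Z\oplus V$.

**Step 1: separating the ramification points.**

Let $D_0$ be the restriction of $D$ to the central fibre. Enlarge $O$ so that the zeros of $D_0$ in the $y$-disc are rational. They form a finite $\bar\Gamma$-set $\Omega$ with cyclic stabilizers.

The algebra $A_0=E_0/(D_0^3)$ is finite free over $O$. The primitive idempotents $\varepsilon^0_\xi$ of $A_0[1/\pi]$ are indexed by $\Omega$. Choose $h\geq0$ with $\pi^h\varepsilon_\xi^0\in A_0$ for all $\xi$. Let $\nu$ be the $s$-adic order of $D_0^3$ modulo $\pi$, put $N=ph+1$, and choose $M>\nu N$.

Make the base change $t_j\mapsto\pi^Mt_j$, $t'_j\mapsto s^Mt'_j$. This gives a system of level $i$ with the same central fibre, and we keep the notation.

Modulo $(\pi^M,s^M)$, both $E$ and $D$ are now obtained from the central fibre by extension of scalars. In particular, $D^3$ is $s^\nu$ times a unit modulo $\pi$. It follows that
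$$(\pi^M,s^M,D_0^3)\subset(\pi^N,D^3).$$
So, with $A=E/(D^3)$, there is an equivariant $O$-algebra map $A_0\to A/\pi^NA$. By Weierstrass preparation, $A$ is finite free over $T$.

Lift the image of $\pi^h\varepsilon_\xi^0$ to $A$ and divide by $\pi^h$, obtaining $\tilde\varepsilon_\xi\in A[1/\pi]$. Up to errors in $\pi A$, these elements are orthogonal idempotents with sum $1$, are permuted by $\bar\Gamma$, and satisfy $\tilde\varepsilon_\xi^{\,p}=\tilde\varepsilon_\xi$. Since we are in characteristic $p$, the limits
$$\varepsilon_\xi=\lim_{r\to\infty}\tilde\varepsilon_\xi^{\,p^r}$$
exist and satisfy these relations exactly. They define an equivariant $k$-algebra map
$$k^\Omega\to A[1/\pi].\tag{4}$$
Through (4), regard the cocycle $\gamma$ of Lemma 5 as taking values in $A[1/\pi](1)$.

**Step 2: fixing the parameters belonging to $Z$.**

For $c\in Z$, the element $\gamma_c$ is a $k$-linear combination of $\bar P$-invariant idempotents. Each such idempotent comes from $\Lambda[1/\pi]$: take the $\bar P$-norm of any lift to $E[1/\pi]$. Lifting on a basis of $Z$ and averaging over $C$, we obtain an equivariant lift $\mu:Z\to\Lambda[1/\pi](1)$ of $\gamma|_Z$.

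Choose $0\ne a\in O$ so divisible by $\pi$ that $a\gamma$ takes values in $A$ and
$$a\mu=\alpha\sum_{j\in J}g_j\lambda_j\qquad\text{with }g_j\in\pi B.$$

Put $T'=O[[t_j,t'_j:j\in J_{i+1}]]$ and $B'=T'[[s]]$. By the formal implicit function theorem, the equations $t_j=g_j$ and $t_j'=0$, for $j\in J$, define a $B'$-algebra map $\varphi_1:B\to B'$. It sends these $t_j$ into $\pi B'$. Put $D_1=\varphi_1(D)$.

For $w_j\in O$, define another $B'$-algebra map $\varphi:B\to B'$ by
$$\varphi(t_j)=\varphi_1(t_j),\qquad\varphi(t'_j)=D_1^3w_j\qquad(j\in J).$$
Then $\varphi\equiv\varphi_1\pmod{D_1^3}$. So $\varphi(D)$ is a unit times $D_1$, and
$$\varphi(\iota|_Z)=\varphi_1(a\mu)+s^eD_1^3\sum_{j\in J}w_j\lambda_j\equiv\varphi(a\mu)\pmod{D_1^3}.$$
Also, $D_1^3$ is $s^\nu$ times a unit modulo $\pi$. Choose the $w_j$ by Lemma 6, applied on the central fibre with $\Delta=s^eD_1^3$ and $\psi=\varphi_1(a\mu)$.

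Base change along $\varphi$, keeping the notation $E,D,A,\iota,b,\gamma$. By (3), $E=T'[[y]]$. Conditions (S1) and (S2), equation (2) and the map (4) persist, and $A$ is finite free over $T'$. The map $\iota|_V$ is unchanged. In addition:

- **(I)** $\iota(c)=a\gamma_c$ in $A$ for all $c\in Z$.
- **(II)** On the central fibre, $\iota|_Z$ is injective modulo $\pi$, and its kernel has order at most $p$ at every point where $D\ne0$.

**Step 3: lifting the cocycle.**

Using (I), lift $a\gamma$ to a cochain $\beta^1:\Gamma\to E(1)$ with
$$\beta^1_{c\sigma}=\iota(c)+\beta^1_\sigma\qquad(c\in Z,\ \sigma\in\Gamma).$$
Since $\iota$ is equivariant, $\partial\beta^1$ is inflated from a $2$-cocycle of $\bar\Gamma$. It is divisible by $D^3$. By (2), it equals $\partial(D^2\rho)$ for a cochain $\rho$ of $\bar\Gamma$.

Thus $\beta=\beta^1-D^2\rho$ is a cocycle of $\Gamma$, and $\beta_c=\iota(c)$ for $c\in Z$.

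By (I) and Lemma 5(i),
$$\Pi_Z(a\gamma_\sigma)=\prod_{c\in Z}(a\gamma_\sigma-a\gamma_c)=0\quad\text{in }A.$$
So the cocycle $\Pi_Z(\beta)$ is divisible by $D^2$. It factors through $\bar\Gamma$ because $\Pi_Z$ kills $\iota(Z)$. By (2), $\Pi_Z(\beta)=\partial\eta_0$ in $E(|Z|)$ for some $\eta_0\in DE$.

Put $\eta=Q'(\eta_0)\in DE\subset\mathfrak m_E^2$ and $b'=b+\beta$. By (1) and (S2),
$$Q(\Pi_V(b'))=\partial(y+\eta)\quad\text{in }E(|V_i|).\tag{5}$$

**Step 4: the new system.**

Define
$$E'=E[y']/\bigl(Q(y')-y-\eta\bigr),\qquad \sigma(y')=\theta(\sigma)^{-|V|}\bigl(y'+\Pi_V(b'_\sigma)\bigr).$$
Since $\Pi_V(b')$ is a cocycle, the formula defines an action of $\Gamma$ on the polynomial ring $E[y']$. By (5), the action descends to $E'$. It satisfies (S2) with the cocycle $b'$.

The ring $E'$ is free of rank $|Z|$ over $E$. It is local, since $Q(Y)\equiv Y^{|Z|}\pmod{\mathfrak m_E}$. The equation $y=Q(y')-\eta$ shows that $y\in\mathfrak m_{E'}^2$. Hence $\mathfrak m_{E'}=(\mathfrak m_{T'},y')$, and $E'=T'[[y']]$ by dimension.

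On the central fibre $\iota|_V=0$, so $c\in Z$ acts by
$$y'\mapsto y'+\iota(c)^{|V|}.\tag{6}$$
An element acting trivially on $k[[y']]$ acts trivially on the subring $k[[y]]$, so it lies in $Z$. By (II) and (6), it is trivial. This proves (S1).

For (S3), let $I'$ be the stabilizer of a point of the central fibre of $E'$. Let $\zeta$ be the image of this point in the central fibre of $E$. By (6),
$$I'\cap Z=\{c\in Z:\iota(c)(\zeta)=0\}.$$

If $D(\zeta)\ne0$, then $I'\subset Z$, and $|I'|\le p$ by (II).

If $D(\zeta)=0$, then $\zeta$ is a point of $A[1/\pi]$. Exactly one idempotent $\varepsilon_\xi$ takes the value $1$ there, and $I'$ fixes this $\xi$. By (I), $\iota(c)(\zeta)=a\gamma_c(\xi)$. So $I'$ is cyclic by Lemma 5(ii).

We have constructed a system of level $i+1$. Theorem C follows by induction. ∎

## 6. Theorem B: sufficiency

Assume (c), and take the action on $O[[y]]$ given by Theorem C. Apply (T3) to its reduction. Pull the resulting cover back along a finite map $X\to\mathbb P^1$ that is étale over $0$ and $\infty$, where $X$ has genus at least two.

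The pullback is smooth, and it is connected because it has a $G$-fixed point. So it is a curve $Y$ of genus $g\ge2$ with a faithful $G$-action. Every stabilizer is either cyclic or equal to $G$ with the given local action.

By (T1), the deformation from Theorem C, used at each $G$-fixed point, extends to a deformation $\mathcal Y$ of $(Y,G)$ over $k[[\pi]]$. All stabilizers on the geometric generic fibre of $\mathcal Y$ are cyclic. By (T4), that fibre lifts to characteristic zero.

Let $\mathcal M$ be the stack over $W(k)$ of genus-$g$ curves with a $G$-action. It is a Deligne–Mumford stack of finite type. The generic fibre of $\mathcal Y$ lies in the closure of the characteristic-zero locus of $\mathcal M$, so its specialization $(Y,G)$ does too. By Lemma 1, $(Y,G)$ lifts over a lifting ring $R$. Completing at a $G$-fixed point of $Y$ gives an action on $R[[z]]$ with faithful reduction. This proves (a). ∎
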